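\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\para}[1]{\medbreak\refstepcounter{subsection}\noindent{\bf\thesubsection\ #1}\ }
\newcommand{\fg}{\mathfrak g}\newcommand{\ft}{\mathfrak t}
\newcommand{\fj}{\mathfrak j}\newcommand{\fu}{\mathfrak u}
\newcommand{\cU}{\mathscr U}\newcommand{\cC}{\mathscr C}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Trans}{Trans}

\begin{document}

\begin{center}\scshape\LARGE Construction of wild $L$-packets\end{center}
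\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ and $G$ a connected reductive group over $F$. The theory of types \cite{BK} describes the representations of $G$ by means of compact open subgroups. One of its main purposes is to make the local Langlands correspondence explicit. This correspondence predicts a partition of the discrete series
\begin{equation}
\mathrm{Irr}_2(G)=\coprod_\varphi\Pi_\varphi
\end{equation}
into finite packets indexed by the discrete parameters $\varphi$. Each packet should carry a stable character, and the characters should satisfy the endoscopic identities.

When $G$ is tamely ramified and $p$ does not divide the order of its Weyl group, the types of Yu \cite{Yu} and of Kim and Yu \cite{KY} account for all representations \cite{Kim,Fi}. Packets were assembled from Yu's representations in \cite{DR1,Ka3}. Fintzen, Kaletha and Spice \cite{FKS} proved the endoscopic identities for regular supercuspidal packets when $p$ is large relative to $G$ and to the ramification of $F$; see \cite{FK,Mi} for later work on the tame theory. For small $p$, supercuspidal representations are constructed in \cite{FSc,LNY} and counted in \cite{LSh}. Fargues and Scholze \cite{FS} attach a semisimple parameter to every representation, and Fu \cite{Fu} finds stable characters in the non-empty elliptic fibres of their map. For general $G$, these works do not produce the packet of a given parameter that comes from a wildly ramified torus.

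Here we construct packets, and prove the identities, {\it for every $G$ and every $p$}. Call a discrete parameter $\varphi$ {\it $c$-regular} if the image of the $c$-th upper ramification group has a maximal torus of $\hat G$ as its connected centralizer. We show that there is a constant $c$, depending only on $G$ and $F$, with the following property. Every $c$-regular $\varphi$ has an explicit packet $\Pi_\varphi$ of compactly induced supercuspidal representations. It has the predicted internal structure, generic member and formal degree (Theorem \ref{packets}). It is stable (Theorem \ref{stable}), and it satisfies the character identities for all endoscopic groups (Theorem \ref{transfer}). The condition on $\varphi$ is generic: if $G$ has compact center, a proportion $1-O(q^{-r})$ of all discrete parameters of depth at most $r$ satisfy it (Theorem \ref{density}). This applies, for example, to $E_8$ over $\mathbb Q_2$. We do not treat the remaining parameters or fields of positive characteristic. Nor do we compare our parametrization with that of \cite{FS}.

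The types have the same shape as those of \cite{Ho2,Ad,Yu}. We replace the Moy--Prasad filtration by a norm adapted to the inducing character. Following Duflo's method for real groups \cite{Du}, we also replace the Weil representation over the residue field by the one over $F$. Its character supplies exactly the terms of the transfer factor which Kaletha \cite{Ka3} found in the tame character formula. The main new point is a formula for the character near every semisimple element, valid on a neighborhood {\it independent of the representation} (Theorem \ref{char}). It reduces every endoscopic identity to a fixed compact set of regular elements, where the identity holds term by term.

\section{Notation and conventions}

\para{} Let $\Gamma\supset W_F\supset I^c$ be the Galois group, the Weil group and the upper ramification groups of $F$. Let $q$ be the order of the residue field and $|\cdot|$ the normalized absolute value, extended to $\bar F$. Fix a character $\psi$ of $F$ whose conductor is the ring of integers. An algebraic group and its group of $F$-points are denoted by the same letter.

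Let $G_0$ be the quasi-split inner form of $G$ and $e(G)$ the Kottwitz sign. Put $\epsilon_G=\epsilon(\frac12,X^*(T_0)\otimes\mathbb C,\psi)$ in Langlands' normalization, where $T_0$ is a minimal Levi subgroup of $G_0$. For semisimple $s$, let $G_s$ be the connected centralizer, and put $D_G(s)=\det(1-\Ad s\mid\fg/\fg_s)$. Fix a non-degenerate invariant symmetric form $\la\,,\ra$ on $\fg$. It induces such forms for centralizers, inner forms and endoscopic groups.

\para{}\label{tori} Let $T$ be an elliptic maximal torus of $G$, with absolute root system $\Phi$ and coroot vectors $H_\alpha$. Let $F_\alpha\supset F_{\pm\alpha}$ be the fields of definition of $\alpha$ and of $\{\pm\alpha\}$. The root $\alpha$ is {\it symmetric} if these differ. We use $\chi$-data \cite[2.5]{LS1} that are trivial for asymmetric roots. Thus, for symmetric $\alpha$, we have characters $\chi_\alpha$ of $F_\alpha^\times$, permuted by $\Gamma$, extending the quadratic characters attached to $F_\alpha/F_{\pm\alpha}$. We only allow $\chi_\alpha$ of order dividing a fixed, sufficiently divisible integer. Since $F$ has characteristic zero, there are then finitely many pairs $(T,\chi)$ up to conjugacy.

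Let $\theta$ be a smooth character of $T$. Fix a small lattice $\ft_0\subset\ft$, and choose $X\in\ft$ such that $\theta(\exp Z)=\psi\la X,Z\ra$ for $Z\in\ft_0$. This determines $X$ up to a bounded error. We may shrink $\ft_0$ finitely many times. Put
\[
a_\alpha=\la X,H_\alpha\ra,\qquad r_\alpha=|\alpha(X)|,\qquad m(X)=\min_{\alpha\in\Phi}r_\alpha .
\]
{\it We always assume that $m(X)$ is large.} The required bound, and all constants $C$, are independent of $\theta$. If $w\ne1$ lies in the absolute Weyl group, some root vanishes on $\ker(w-1)$. Therefore
\begin{equation}\label{apart}
|wX-X|\ge m(X)/C
\end{equation}
for any fixed norm.

\para{}\label{slice} Fix a faithful representation of $G$. Let $\nu(Y)$ be the largest absolute value of an eigenvalue of $Y\in\fg$, and put $\cU(\delta)=\{Y:\nu(Y)\le\delta\}$. Let $\cC$ be a semisimple conjugacy class of $G$. Recall that, for $\delta$ at most some $\delta_\cC>0$, the map
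\[
\{(s,Y):s\in\cC,\ Y\in\fg_s\cap\cU(\delta)\}\longrightarrow G,\qquad (s,Y)\mapsto s\exp Y
\]
is an analytic isomorphism onto an open and closed set $\Omega(\cC,\delta)$. (It is a submersion, and $s$ is recovered continuously from the generalized eigenspaces of $s\exp Y$.) If $s\exp Y\in T$, then $T$ fixes $s$ and $Y$, so $s\in T$ and $Y\in\ft$.

For a connected reductive group $M$ and a regular semisimple $X\in\mathfrak m$, give the orbit $\Ad(M)X$ the measure defined by the symplectic form $\la X,[A,B]\ra$. Its Fourier transform, taken with the kernel $\psi\la\,,\ra$, is a function $\hat\mu^M_X$ which is locally constant on the regular set. Characters of irreducible representations are likewise regarded as functions \cite{HC}.

\section{Weil operators}

\para{} Let $(V,\omega)$ be a symplectic space over $F$, with its self-dual measure. Let $(\varrho,S)$ be the smooth Heisenberg representation, so that
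\[
\varrho(v)\varrho(v')=\psi(\tfrac12\omega(v,v'))\varrho(v+v').
\]
Let $L$ be a lattice whose annihilator $L^\perp$ under $\psi\circ\omega$ satisfies $\psi(\frac12\omega(L^\perp,L^\perp))=1$. Averaging over $L^\perp$ defines a projection $P$ onto a subspace $S_L$. This space is irreducible under $\varrho(L)$, and $\tr(P\varrho(v))=\vol(L)1_{L^\perp}(v)$.

For $g\in\mathrm{Sp}(V)$ with $g-1$ invertible, put
\[
Q_g(v)=\tfrac12\omega((g-1)^{-1}v,v),\qquad M(g)=|\det(g-1)|^{-1/2}\int_V\psi(Q_g(v))\varrho(v)\,dv.
\]
The integral is the limit of the integrals over large lattices. Formulas of the following kind are well known (cf.\ \cite{Ho1,Th}). We include proofs because we need the exact constants, also for $p=2$.

\begin{lemma}\label{weil}
{\rm(a)} $M(g)$ is well defined, and $M(g)\varrho(v)=\varrho(gv)M(g)$.

{\rm(b)} If $gL=L$ and $\psi\circ Q_g$ is trivial on $L^\perp$, then
\[
\tr\bigl(P\varrho(v)M(g)\bigr)=|\det(g-1)|^{-1/2}\psi(Q_g(v))\,1_{(g-1)L}(v).
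\]
\end{lemma}

\begin{proof}
At $v=(g-1)x$ the integrand is $\varrho(gx)\varrho(x)^{-1}$. Replacing $x$ by $x+y$ multiplies it by $\varrho(gy)$ on the left and by $\varrho(y)^{-1}$ on the right. On a fixed vector, and for $y$ in a small lattice, this is multiplication by $\psi(\omega(gy,(g-1)x))$. So only a bounded set of $x$ contributes. The same substitution, with $y$ arbitrary, finishes the proof of (a).

For (b), write the variable of integration as $y-v$. The trace is $|\det(g-1)|^{-1/2}$ times the average over $y\in L^\perp$ of $\psi(Q_g(y-v)+\frac12\omega(v,y))$. The adjoint of $(g-1)^{-1}$ is $-1-(g-1)^{-1}$. Hence the argument of $\psi$ equals $Q_g(v)+Q_g(y)-\omega((g-1)^{-1}v,y)$, and (b) follows.
\end{proof}

\para{} We return to \ref{tori}. Put $\omega(A,B)=\la X,[A,B]\ra$ and $V=[\ft,\fg]$. Then $V$ is the orthogonal sum of symplectic spaces $V_O$, indexed by the orbits $O$ of $\Gamma\times\{\pm1\}$ on $\Phi$. Accordingly $S=\bigotimes S_O$.

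Let $\alpha\in O$ be symmetric. Put $k=F_\alpha$, $k_+=F_{\pm\alpha}$, $a=a_\alpha$ and $\chi=\chi_\alpha$, and denote the involution of $k/k_+$ by a bar. Choose a root vector $e_\alpha$ over $k$, and write $[e_\alpha,\bar e_\alpha]=bH_\alpha$ with $b\in k_+^\times$. The coefficient of $e_\alpha$ identifies $V_O$ with $k$. Then
\[
\omega(x,y)=\tr_{k/F}(ab\,x\bar y),
\]
and $t\in T$ acts by the element $z=\alpha(t)$ of $k^1=\{z:z\bar z=1\}$.

If $\alpha$ is asymmetric, the same description holds with $k_+=F_\alpha$, $k=k_+\times k_+$, $a=(a_\alpha,-a_\alpha)$, $b=1$, $\chi=1$ and $z=(\alpha(t),\alpha(t)^{-1})$. In both cases let $\lambda_O$ be the Weil index of $x\mapsto\psi(\tr_{k_+/F}(bx\bar x))$. It is $1$ in the asymmetric case.

\begin{prop}\label{rep}
The operators $W_O(1)=1$ and
\[
W_O(z)=\lambda_O^{-1}\,\chi\Bigl(\frac{z-1}{a}\Bigr)M(z)\qquad(z\ne1)
\]
form a representation of $k^1$ on $S_O$.
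\end{prop}

\begin{proof}
We have $Q_z(x)=\tr_{k_+/F}\bigl(\frac{ab}2\frac{z+1}{z-1}x\bar x\bigr)$. If $z,z',zz'\ne1$, it follows that
\[
Q_z(x)+Q_{z'}(x)=\tr_{k_+/F}(nb\,x\bar x),\qquad n=\frac{a(zz'-1)}{(z-1)(z'-1)}\in k_+^\times .
\]
The Gauss integral of this form is $\lambda_O\chi(n)|a/n|_k^{1/2}$. By Schur's lemma, $M(z)M(z')$ is a multiple of $M(zz')$. Comparing traces on $S_L$ for large $L$, by Lemma \ref{weil}(b), shows that the multiple is $\lambda_O\chi(n)$. This gives $W_O(z)W_O(z')=W_O(zz')$. Finally, $W_O(z)W_O(z^{-1})W_O(y)=W_O(y)$ for $y\neq1,z$, and $W_O(y)$ is invertible.
\end{proof}

\para{}\label{tau} Let $W=\bigotimes W_O$ be the resulting representation of $T$ on $S$. For $t\in T$ put
\[
\Delta_{II}(t)=\prod_O\chi_\alpha\Bigl(\frac{\alpha(t)-1}{a_\alpha}\Bigr),\qquad
\tau(t)=|D_G(t)|^{-1/2}\Delta_{II}(t)\prod_O\lambda_O^{-1}.
\]
Both products run over the orbits with $\alpha(t)\ne1$. By Lemma \ref{weil}(b), $\tau(t)$ is the product of the traces of $t$ on the corresponding factors of $S_L$, when $L=\bigoplus L_O$ is large.

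A theorem of Kottwitz \cite[Theorem 4.10, Corollary 4.11]{Ka1} states that the product of $\lambda_O$ over all orbits is $e(G)\epsilon_T/\epsilon_G$. Applying it to $G$ and to $G_t$, we obtain
\begin{equation}\label{kottwitz}
\tau(t)=e(G)e(G_t)\,\frac{\epsilon_G}{\epsilon_{G_t}}\,|D_G(t)|^{-1/2}\Delta_{II}(t).
\end{equation}

\section{Construction of types}

\para{Norms.} Let $E/F$ be a finite Galois extension splitting all maximal tori of $G$ and $G_0$. Write $A\in\fg\otimes E$ as $\sum A_\alpha$, with $\alpha\in\Phi\cup\{0\}$, and let $A_V$ be its component in $V\otimes E$. Fix an $N_G(T)$-invariant norm with $|A|=\max|A_\alpha|$. Scale it so that $|[A,B]|$ and $|\la A,B\ra|$ are at most $|A||B|$.

We use two auxiliary numbers $R$ and $\delta$, with
\[
1\ll R\ll\delta^{-1}\ll m(X).
\]
This means that each exceeds a bound depending on the preceding ones, and not on $\theta$. The constants $C$ do not depend on $R$ or $\delta$. Put $r_0=\delta^{-2}$ and
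\[
\|A\|=\max r_\alpha^{1/2}|A_\alpha|,\qquad \|A\|'=\max r_\alpha^{-1/2}|A_\alpha|.
\]
If $\alpha,\beta,\alpha+\beta\in\Phi\cup\{0\}$, then $r_{\alpha+\beta}\le\max(r_\alpha,r_\beta)\le\delta^2r_\alpha r_\beta$. Hence
\begin{equation}\label{norms}
\begin{gathered}
\|[A,B]\|\le\delta\|A\|\|B\|,\qquad \|[A,B]\|'\le\delta\|A\|\|B\|',\\
\|[X,A]\|'=\|A_V\|,\qquad |\omega(A,B)|\le\|A\|\|B\|.
\end{gathered}
\end{equation}
On each $V_O$ the two norms are multiples of the fixed one. So, for $A\in V_O$ and $r>0$,
\begin{equation}\label{nondeg}
\psi(\omega(B,A))=1\ \text{ for all $B\in V_O$ with $\|B\|\le r$}\quad\Longrightarrow\quad\|A\|\le C/r.
\end{equation}

\para{The construction.} Put
\[
\fj=\{A\in\fg:\|A\|\le R\},\qquad L=\fj\cap V,\qquad \fj_1=(\fj\cap\ft)\oplus L^\perp .
\]
These lattices are $T$-stable, since $T$ is elliptic. The lattice $L^\perp$ lies between the balls of radii $1/R$ and $C/R$ in $V$.

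The coefficients of degree $n$ in the Campbell--Hausdorff series have absolute value at most $C^n$. By \eqref{norms}, for $A,B\in\fj$ the element $A*B=\log(\exp A\exp B)$ therefore satisfies
\begin{equation}\label{bch}
\|A*B-A-B\|\le C\delta\|A\|\|B\|,\qquad
\bigl|\la X,A*B-A-B\ra-\tfrac12\omega(A,B)\bigr|\le C\delta R^3 .
\end{equation}
Thus $K=\exp\fj$ is a compact open subgroup normalized by $T$, and $T\cap K=\exp(\fj\cap\ft)$. Put $J=TK$. The map $Z+A\mapsto Z*A$, for $Z\in\fj\cap\ft$ and $A\in L$, differs from the identity by a contraction. So it is an isometry of $\fj$ onto itself. In particular, each element of $J$ is uniquely $t\exp A$ with $t\in T$ and $A\in L$.

Define operators on $S_L$ by
\[
\kappa(t\exp A)=\theta(t)\,\psi\la X,A\ra\,W(t)\varrho(A_V)\qquad(t\in T,\ A\in\fj).
\]

\begin{thm}\label{irred}
This formula defines an irreducible representation $\kappa$ of $J$, and $\pi(T,\theta)=\text{\rm c-Ind}_J^G\kappa$ is irreducible and supercuspidal.
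\end{thm}

\begin{proof}
For $v\in L$, the operator $\varrho(v)$ on $S_L$ depends only on $v$ modulo $2L^\perp$. Hence \eqref{bch} shows that $\exp A\mapsto\psi\la X,A\ra\varrho(A_V)$ is a representation of $K$. It is irreducible. By Lemma \ref{weil}(a), conjugation by $W(t)$ corresponds to conjugation by $t$.

We must check that $W$ is trivial on $S_L$ for $t\in T\cap K$. The corresponding $z\in k^1$ is within $C\delta R$ of $1$. So $(z-1)L_O\subset2L_O^\perp$, and $W_O(z)$ is a scalar on $S_{L_O}$. By Lemma \ref{weil}(b), $W_O(-z)$ and $W_O(-1)$ have the same non-zero trace on this space. The scalar is therefore $1$.

It remains to show that every $g\in G$ intertwining $\kappa$ lies in $J$. For $A\in\fj_1$, the operator $\kappa(\exp A)$ is the scalar $\psi\la X,A\ra$. The annihilator of $\fj_1$ under $\psi\la\,,\ra$ is the sum of $[X,L]$ and a lattice in $\ft$, and it lies in the ball $\|Y\|'\le R$. Consequently
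\[
\Ad(g)(X+Y_1)=X+Y_2\qquad\text{with }\|Y_i\|'\le R.
\]
For $\|Y\|'\le R$ and $A\in\fj$, \eqref{norms} gives
\[
\|\Ad(\exp A)(X+Y)-X-Y-[A,X]\|'\le C\delta R\|A\| .
\]
So $K$ preserves the set of such $X+Y$. Take a point of a $K$-orbit at which $\|Y_V\|'$ is minimal, and take $A\in L$ with $[A,X]=-Y_V$. Since $\|A\|=\|Y_V\|'$, the estimate forces $Y_V=0$.

After changing $g$ within $KgK$, we may thus assume $Y_i\in\ft$. Then $|Y_i|\le R/\delta$, so $X+Y_i$ is regular and $g$ normalizes $T$. By \eqref{apart}, $g\in T$.
\end{proof}

By \cite[Proposition 5.4]{BK}, the restriction of $\kappa$ to the maximal compact subgroup of $J$ is a type for the inertial class of $\pi(T,\theta)$.

\para{Independence of choices.}\label{choices} If $R\le R'$ and $\delta\le\delta'$, then $J\subset J'$ and $\kappa\subset\kappa'|J$. The two irreducible induced representations are then isomorphic. Any two pairs $(R,\delta)$ can be compared with their minimum. So they give the same $\pi(T,\theta)$ once $m(X)$ is large.

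Next, replace $X$ by another choice $X'$. Then $a'/a\in k_+$ is close to $1$. Multiplication by its square root near $1$ is an isometry $(V_O,\omega')\to(V_O,\omega)$ commuting with $k^1$. It moves elements of $L$ by elements of $2L^\perp$, and $\chi(a')=\chi(a)$. Hence $\kappa$ is unchanged.

Finally, a change of $\chi$-data multiplies $\Delta_{II}$ and $W$ by one and the same character of $T$. Thus $\pi(T,\theta)$ depends on $(\theta,\chi)$ only through the function $\theta\Delta_{II}$.

\section{Characters}

Let $\Theta_\kappa$ be the character of $\kappa$, extended by zero to $G$. For $s\in T$ put $K_s=\exp(\fj\cap\fg_s)$, with Haar measure of mass $1$. The first lemma adapts an argument of Murnaghan \cite{Mu}.

\begin{lemma}\label{kirillov}
Let $s\in T$ and $Y\in\fg_s\cap\cU(\delta)$. Then
\[
\int_{K_s}\psi\la X,\Ad(h)Y\ra\,dh=\psi\la X,Y\ra\,1_{\fj_1}(Y).
\]
\end{lemma}

\begin{proof}
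Put $n=\max(R,\|Y\|)$ and $r=R^2/n$. Let $Y'\in\Ad(K_s)Y$, so that $\|Y'\|=\|Y\|$. For $A\in\fg_s$ with $\|A\|\le r$, we have
\[
\psi\la X,\Ad(\exp A)Y'\ra=\psi\la X,Y'\ra\,\psi(\omega(A,Y')),
\]
because the omitted terms are at most $C\delta r^2n\le C\delta R^3$. If $Y\in\fj$, then $r=R$, and we conclude by taking $Y'=Y$.

Suppose that $Y\notin\fj$ and that the integral is non-zero. Average first over the above $A$. By \eqref{nondeg}, some $Y'$ satisfies $\|Y'_V\|\le Cn/R^2$. Its component $Y_0'$ in $\ft$ then has $|Y'_0|=\delta n$, and $|Y'_V|\le CR^{-2}|Y'_0|$. The function $\nu$ is continuous, homogeneous, and positive on $\ft\smallsetminus\{0\}$. It follows that $\nu(Y)=\nu(Y')\ge\delta n/C>\delta$, a contradiction.
\end{proof}

\begin{lemma}\label{support}
Fix a semisimple class $\cC$, and let the bounds on $R,\delta,m(X)$ depend on it. Let $s\in\cC$ and $Y\in\fg_s\cap\cU(\delta)$.

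{\rm(a)} If $\Theta_\kappa(s\exp Y)\ne0$, then $s$ is $K$-conjugate to an element of $T$.

{\rm(b)} If $s\in T$, then
\[
\Theta_\kappa(s\exp Y)=\theta(s)\tau(s)\vol(L\cap\fg_s)\int_{K_s}\psi\la X,\Ad(h)Y\ra\,dh .
\]
\end{lemma}

\begin{proof}
The set $\cC\cap T$ is finite. Take $R$ so large that Lemma \ref{weil}(b) applies to $t$ on $V_O$ whenever $t\in s'(T\cap K)$, $s'\in\cC\cap T$ and $\alpha(s')\ne1$.

Let $\gamma=t\exp A\in\Omega(\cC,\delta)$, with $t\in T$ and $A\in L$. The rational characters of $G$ are bounded on $\Omega(\cC,\delta)$, and $T$ is elliptic, so $t$ lies in a fixed compact set. Moreover $|A|\le Rm(X)^{-1/2}$. Since $\Omega(\cC,\delta)$ is open and closed and $m(X)$ is large, it contains $t$. By \ref{slice}, $t=s'\exp Z$ with $s'\in\cC\cap T$ and $Z\in\ft\cap\cU(\delta)\subset\fj$. We have shown that
\begin{equation}\label{near}
J\cap\Omega(\cC,\delta)\subset(\cC\cap T)K.
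\end{equation}

(a) Let $\gamma=s\exp Y\in s'K$. Decompose $V=V'\oplus V''$, where $V''=V\cap\fg_{s'}$ and $V'$ is the sum of the other $V_O$. Every $K$-conjugate of $\gamma$ has the form $t\exp(A'+A'')$, with $t\in s'(T\cap K)$ and $A'+A''\in L$. Choose one with $\|A'\|$ minimal.

Since $\Theta_\kappa(\gamma)\ne0$, Lemma \ref{weil}(b) shows that $A'=(1-\Ad t^{-1})B$ for some $B\in L\cap V'$. We have $\|B\|\le C\|A'\|$. By \eqref{bch}, conjugation by $\exp B$ changes our element into $t\exp(A''+B_1)$, with $\|B_1\|\le C\delta R\|B\|$. Rewrite this as $t_1\exp A_1$ with $A_1\in L$. Then $\|A_1-A''\|\le\|B_1\|$. Minimality forces $A'=0$.

Thus a $K$-conjugate of $\gamma$ lies in $s'K_{s'}$. Since $\fj\subset\cU(\delta_\cC)$, the injectivity in \ref{slice} shows that $s$ is $K$-conjugate to $s'$.

(b) By \eqref{near} for the class $\{1\}$, we have $s\exp Y\in J$ only if $Y\in\fj$. For such $Y$, the trace of $\kappa(s\exp Y)$ is a product over the orbits $O$. Those with $\alpha(s)\ne1$ contribute $\tau(s)$. The others contribute $\vol(L\cap\fg_s)1_{\fj_1}(Y)$. Now apply Lemma \ref{kirillov}.
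\end{proof}

The next formula is the analogue of that of \cite{Bo} for real groups. For its tame counterparts, see \cite{KM,DS,FKS}.

\begin{thm}\label{char}
Let $s\in G$ be semisimple. There is $\delta>0$ such that, for all $(T,\theta)$ with $m(X)$ large and all regular semisimple $Y\in\fg_s\cap\cU(\delta)$,
\[
\Theta_{\pi(T,\theta)}(s\exp Y)=\sum_{\substack{g\in T\backslash G/G_s\\ gsg^{-1}\in T}}\theta(gsg^{-1})\,\tau(gsg^{-1})\,\hat\mu^{G_s}_{\Ad(g)^{-1}X}(Y).
\]
\end{thm}

\begin{proof}
By \ref{choices}, we may take $R$ and $\delta$ as in Lemma \ref{support}, for the class $\cC$ of $s$. For $\beta\in C_c^\infty(\fg_s\cap\cU(\delta))$ and $g\in J\backslash G$, put
\[
I(g)=\int\Theta_\kappa(gs\exp(Y)g^{-1})\beta(Y)\,dY.
\]
By part (a) of that lemma, $I$ is supported on the double cosets $JgG_s$ with $gsg^{-1}\in T$.

Two elements of $\cC\cap T$ which are $J$-conjugate differ by an element of the small group $T\cap K$, so they are equal. The centralizer of $s'\in T$ in $J$ is $TK_{s'}\subset G_{s'}$. Hence the double cosets above are indexed by the finite set in the statement.

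Consider one of them. After conjugation we may assume that $g=1$. We have $\vol(TK_s/T)=\vol(L\cap\fg_s)$. So, by part (b), for $h\in G_s$ the number $I(h)$ is $\theta(s)\tau(s)$ times the integral of the Fourier transform of $\beta$ over $\Ad(h^{-1}K_s)X$. These open sets partition the closed orbit $\Ad(G_s)X$. Therefore $I$ has finite support, and $\sum_gI(g)$ is the integral of $\beta$ against the right side of the formula.

For a test function $f$ on $G$, the trace of $\pi(f)$ is $\sum_{g\in J\backslash G}\int\Theta_\kappa(g\gamma g^{-1})f(\gamma)\,d\gamma$. Let $f(\gamma)d\gamma$ be the push-forward of $dx\,\beta(Y)dY$ under the submersion $(x,Y)\mapsto xs\exp(Y)x^{-1}$, where $dx$ is the probability Haar measure of a compact open subgroup. We obtain $\int\Theta_\pi(s\exp Y)\beta(Y)\,dY=\sum_gI(g)$.
\end{proof}

\begin{cor}\label{regular}
Fix a compact set of strongly regular elements of $G$. For $\gamma$ in this set and $m(X)$ large,
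\[
|D_G(\gamma)|^{1/2}\,\Theta_{\pi(T,\theta)}(\gamma)=e(G)\frac{\epsilon_G}{\epsilon_T}\sum_{\substack{g\in T\backslash G\\ g\gamma g^{-1}\in T}}(\theta\Delta_{II})(g\gamma g^{-1}).
\]
\end{cor}

\begin{proof}
On the regular elements of $T$, the function $\tau$ is a multiple of a locally constant function independent of $X$. Apply the theorem at finitely many strongly regular $s$, and use \eqref{kottwitz}.
\end{proof}

On $\gamma\exp\Lambda$, where $\Lambda$ is a fixed small lattice in $\fg_\gamma$, the term of $g$ is a non-zero multiple of the character $\psi\la\Ad(g)^{-1}X,\cdot\ra$ of $\Lambda$. By \eqref{apart}, distinct $G(\bar F)$-conjugates of $X$ in $\fg_\gamma$ give distinct characters of $\Lambda$. We refer to this as the {\it independence of terms}.

\begin{cor}\label{equiv}
If $\pi(T,\theta)\simeq\pi(T',\theta')$, with $m(X)$ and $m(X')$ large, then $(T,\theta\Delta_{II})$ and $(T',\theta'\Delta'_{II})$ are $G$-conjugate.
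\end{cor}

\begin{proof}
Apply Corollary \ref{regular} to a finite union of strongly regular cosets of $\exp\Lambda$ in $T$ which generates $T$. By the independence of terms, we may conjugate so that $T'=T$ and $\theta'=\theta$ on $\exp\Lambda$. We may then take $X'=X$, and use the same $\chi$-data. The terms with $g=1$ agree on each coset, so $\theta'=\theta$.
\end{proof}

\begin{prop}\label{unique}
Let $s\in G$ be semisimple and $\delta>0$ small. There is a compact set $\Xi\subset\fg_s\cap\cU(\delta)$, with $s\exp\Xi$ strongly regular, that has the following property. For $m(X)$ large, the functions $\hat\mu^{G_s}_{X'}$ are linearly independent on $\Xi$, where $X'$ runs over the $G_s$-orbits in $\fg_s$ that are $G(\bar F)$-conjugate to $X$.
\end{prop}

\begin{proof}
The centralizer $T'$ of $X'$ is elliptic. Choose a character $\theta'$ of $T'$ attached to $X'$. By Theorem \ref{char} for the identity of $G_s$, we have $\hat\mu_{X'}^{G_s}=\Theta_{\pi(T',\theta')}\circ\exp$ on a fixed neighborhood of $0$. Here $\pi(T',\theta')$ is formed in $G_s$.

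Choose representatives for the finitely many classes of Cartan subalgebras of $\fg_s$. In each, take a small coset of a lattice, close to $0$, on which $\exp Y$ and $s\exp Y$ are strongly regular in $G_s$ and $G$ respectively. Let $\Xi$ be the union. The assertion follows from Corollary \ref{regular} for $G_s$ and the independence of terms.
\end{proof}

\section{Construction of packets}

\para{The parameters.}\label{param} Let $\varphi:W_F\times\mathrm{SL}_2(\mathbb C)\to{}^LG$ be a discrete parameter, and $S_\varphi$ its centralizer in $\hat G$. Take $c$ so large that $I^c\subset W_E$, and regard $\varphi(I^c)$ as a subgroup of $\hat G$. Assume that $\varphi$ is $c$-regular, so that the connected centralizer of $\varphi(I^c)$ is a maximal torus $\hat T$.

Then $\varphi$ is trivial on $\mathrm{SL}_2(\mathbb C)$, and $\varphi(W_F)$ normalizes $\hat T$. As in \cite[\S\S5.1--5.2]{Ka3}, this action defines an $F$-torus $T$, together with stable classes of {\it admissible} embeddings of $T$ as an elliptic maximal torus in $G_0$ and in $G$. The $\chi$-data define an embedding $\xi:{}^LT\to{}^LG$ \cite[2.6]{LS1}. We have $\varphi=\xi\circ\varphi_\theta$, where $\varphi_\theta$ is the parameter of a character $\theta$ of $T$. The function $\theta\Delta_{II}$ does not depend on the $\chi$-data \cite[3.3, 3.5]{LS1}. None of these facts requires tameness.

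Let $\alpha\in\Phi$. The group $W_{F_\alpha}$ acts on the root space of $\hat\fg$ belonging to $\alpha^\vee$ by the character $\theta\circ N_{F_\alpha/F}\circ\alpha^\vee$, times a unitary character of bounded conductor. On a fixed neighborhood of $1$, it therefore acts by
\begin{equation}\label{rootchar}
\exp x\mapsto\psi(\tr_{F_\alpha/F}(a_\alpha x)).
\end{equation}
Thus $c$-regularity implies $m(X)\ge q^c/C$, and it follows from $m(X)\ge Cq^c$. From now on we take $c$ large enough for the finitely many applications of \S\S4--5 that follow.

An element of $S_\varphi$ normalizes $\hat T$. Its image in the Weyl group fixes $\varphi|W_E$, so it moves $X$ by a bounded amount. By \eqref{apart}, $S_\varphi=\hat T^\Gamma$.

\para{The packets.} For an admissible $j:T\to G$, put $\pi_j=\pi(jT,\theta\circ j^{-1})$, and let $\Pi_\varphi$ be the set of these representations. By \ref{choices}, it depends only on the class of $\varphi$.

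Fix an $F$-pinning of $G_0$, with unipotent radical $U$. Let $\ell$ be the linear form on $\fu$ which is $1$ on the pinned root vectors and $0$ on $[\fu,\fu]$. The character $\exp Y\mapsto\psi(\ell(Y))$ of $U$ defines a Whittaker datum $\mathfrak w$. By Kostant's theorem, each regular stable class in $\fg_0$ meets
\[
\mathscr K=\{Y\in\fg_0:\la Y,\cdot\ra=\ell\text{ on }\fu\}
\]
in a single $U$-orbit. So there is an admissible $j_0:T\to G_0$ with $j_0X\in\mathscr K$, unique up to conjugacy.

Realize $G$ as a rigid inner twist of $G_0$ \cite{Ka2}. This involves a finite cover of $\hat G$. Let $S_\varphi^+$ and $Z^+$ be the preimages of $S_\varphi$ and $Z(\hat G)^\Gamma$ in it. The twist determines a character $\zeta_G$ of $\pi_0(Z^+)$. By the duality of \cite[\S5]{Ka2}, the map $j\mapsto\inv(j_0,j)$ is a bijection from the $G$-classes of admissible embeddings to the characters of $\pi_0(S^+_\varphi)$ extending $\zeta_G$. We put $\la\pi_j,x\ra=\la\inv(j_0,j),x\ra$ for $x\in S^+_\varphi$.

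\begin{thm}\label{packets}
For $c$ large and $\varphi$ $c$-regular, the following hold.
\begin{itemize}
\item[\rm(a)] The map $\pi\mapsto\la\pi,\cdot\ra$ is a bijection from $\Pi_\varphi$ to the characters of $\pi_0(S_\varphi^+)$ extending $\zeta_G$. Inequivalent parameters have disjoint packets.
\item[\rm(b)] If $G=G_0$, with the trivial twist, then $\pi\in\Pi_\varphi$ is $\mathfrak w$-generic if and only if $\la\pi,\cdot\ra=1$.
\item[\rm(c)] The formal degree conjecture of \cite{HII} holds. That is, each $\pi\in\Pi_\varphi$ has formal degree $|\gamma(0,\Ad\circ\varphi,\psi)|/|S^\natural_\varphi|$. Here $\Ad$ and the centralizer $S_\varphi^\natural$ refer to the dual group of $G/A_G$, where $A_G$ is the maximal split central torus.
\end{itemize}
\end{thm}

\begin{proof}
(a) By Corollary \ref{equiv}, $\pi_j$ determines $jT$ and the function $(\theta\Delta_{II})\circ j^{-1}$ up to conjugacy. These determine $\varphi$. By \eqref{apart}, they also determine the class of $j$.

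(b) Identify $T$ with $jT$. By Mackey theory, $\pi_j$ is generic if and only if
\[
\int_\fu\Theta_\kappa(g^{-1}\exp(Y)g)\,\psi(-\ell(Y))\,dY\ne0
\]
for some $g\in G$. Apply Lemma \ref{support}(b) with $s=1$. It shows that $Y\mapsto\Theta_\kappa(g^{-1}\exp(Y)g)$ is the Fourier transform of a positive measure on the dual of $\fu$, whose support is the image of $\Ad(gK)X$. This function has compact support, so the measure has a locally constant density. The integral is a multiple of that density at $\ell$. It is therefore non-zero exactly when $\Ad(gK)X$ meets $\mathscr K$.

(c) The measures of \cite{HII}, as corrected there, come from invariant forms of top degree taking the value $\pm1$ on a Chevalley basis over $\bar F$. The self-dual measure on $V$ is $\prod_\Phi|a_\alpha|^{1/2}$ times the resulting measure on $\fg/\ft$. Since $\dim\kappa=\vol(L)$, the formal degree is
\[
\frac{\dim\kappa}{\vol(J/A_G)}=\frac{\prod_{\alpha\in\Phi}|a_\alpha|^{1/2}}{\vol(T/A_G)}.
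\]
The conjecture is known for tori \cite[Lemma 3.5]{HII}. So the Lie algebra of the dual of $T/A_G$ contributes $|S_\varphi^\natural|/\vol(T/A_G)$ to $|\gamma|$.

The root spaces in the $\Gamma$-orbit of $\alpha^\vee$ form a representation induced from the ramified unitary character \eqref{rootchar}. Its Artin conductor $n$ satisfies $q^n=|a_\alpha|^{[F_\alpha:F]}$. It contributes $q^{n/2}$ to $|\gamma|$, and (c) follows.
\end{proof}

\section{Stability and endoscopic transfer}

\para{}\label{inputs} Let $(H,x,\eta)$ be an elliptic endoscopic datum, with $x$ lifted to the cover of $\hat G$. There are finitely many classes of elliptic data, and we fix $H$ and $\eta$ in each. The notation will assume that $\eta$ is an embedding ${}^LH\to{}^LG$. In general, $H$ is replaced by a $z$-extension and $T$, on the side of $H$, by its preimage. The products $\Delta(y,\gamma)f(y)$ below are then invariant under the central kernel, and the argument is the same.

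Let $\Delta$ be the transfer factor normalized by $\mathfrak w$ and the rigid twist (\cite[5.3]{KS}, \cite[5.3]{Ka2}), without the term $\Delta_{IV}$. For a stable function $f$ on $H$, put
\[
(\Trans f)(\gamma)=|D_G(\gamma)|^{-1/2}\sum_y\Delta(y,\gamma)|D_H(y)|^{1/2}f(y),
\]
where $y$ runs over the stable classes. By the Weyl integration formula, this is dual to the transfer of test functions. We use the same notation for Lie algebras. Let $S\hat\mu^M_X$ be the sum of the $\hat\mu^M_{X'}$ over the orbits $X'$ in the stable class of $X$.

We need three known results. The first two are due to Waldspurger \cite[\S1]{W1}, given \cite{W2,Ngo}. The third is the descent theorem of Langlands and Shelstad \cite[\S1]{LS2}. They are used in the same way in \cite{Ka1,FKS}.
\begin{itemize}
\item[(i)] The number $e(M)S\hat\mu^M_X(Y)$ is unchanged when $X$ and $Y$ are replaced by stable conjugates, in $M$ or in an inner form of $M$.
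\item[(ii)] Let $M'$ be endoscopic for $M$, and let $X'\in\mathfrak m'$ be $M$-regular. Then $\Trans S\hat\mu^{M'}_{X'}$ is a linear combination of the $\hat\mu^M_X$ with $X$ corresponding to $X'$.
\item[(iii)] Let $s\in G$ be semisimple. There are $\delta>0$, finitely many semisimple $s_i\in H$, each with an endoscopic datum for $G_s$ whose group is $H_{s_i}$, and constants $c_i$, such that
\[
(\Trans f)(s\exp Y)=\sum_ic_i\Trans\bigl(f(s_i\exp\,\cdot\,)\bigr)(Y)
\]
for every stable $f$ and every $Y\in\fg_s\cap\cU(\delta)$ with $s\exp Y$ strongly regular.
\end{itemize}

We also use the following observation. Choose $\delta$ for every semisimple class $\cC$. Then finitely many of the sets $Z(G)\Omega(\cC,\delta)$ cover the elements of $G$ that are compact modulo the center. Indeed, these elements are conjugate into finitely many subgroups that are compact modulo the center. The characters of the $\pi_j$ vanish at all other elements.

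\begin{thm}\label{stable}
For $c$ large and $\varphi$ $c$-regular, the character $S\Theta_\varphi=e(G)\sum_{\pi\in\Pi_\varphi}\Theta_\pi$ is stable. Its multiples are the only stable linear combinations of these $\Theta_\pi$.
\end{thm}

\begin{proof}
Sum the formula of Theorem \ref{char} over the packet. We get a sum over the $G_s$-classes of admissible $j$ with $s\in jT$. By \eqref{kottwitz}, the coefficient depends only on $j^{-1}s$. Hence
\begin{equation}\label{stexp}
S\Theta_\varphi(s\exp Y)=\frac{\epsilon_G}{\epsilon_{G_s}}|D_G(s)|^{-1/2}\sum_j(\theta\Delta_{II})(j^{-1}s)\;e(G_s)S\hat\mu^{G_s}_{jX}(Y),
\end{equation}
where $j$ now runs over the stable classes of such embeddings in $G_s$. We may use one $\delta$ for the finitely many classes $G(\bar F)$-conjugate to $s$.

Suppose that $g\in G(\bar F)$ carries a strongly regular $s\exp Y$ to a rational element $s'\exp Y'$. It induces an inner twist $G_s\to G_{s'}$. Elliptic tori transfer to inner forms, so this twist matches the two sets of $j$. It preserves $j^{-1}s$. By (i), the two values of \eqref{stexp} agree. The observation in \ref{inputs} shows that one $c$ suffices for all $s$.

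Finally, evaluate a stable combination $\sum c_j\Theta_{\pi_j}$ at $jt$, with $t$ in a fixed small strongly regular coset in $T$. The coefficient of the term $(\theta\Delta_{II})(t)$ is $c_j$ times a factor independent of $j$. By the independence of terms, all the $c_j$ are equal.
\end{proof}

\begin{thm}\label{transfer}
For $c$ large, for every endoscopic datum $(H,x,\eta)$ as in \ref{inputs} and every $c$-regular $\varphi=\eta\circ\varphi_H$,
\[
\Trans S\Theta_{\varphi_H}=e(G)\sum_{\pi\in\Pi_\varphi}\la\pi,x\ra\,\Theta_\pi .
\]
\end{thm}

\begin{proof}
The parameter $\varphi_H$ is $c$-regular. It defines the same torus $T$, whose roots in $H$ form a subset of $\Phi$. Use the restricted $\chi$-data, and let $\theta_H$ be the resulting character. The embeddings $\eta\circ\xi_H$ and $\xi$ differ by the parameter of a character $\mu$ of $T$, so $\theta=\mu\theta_H$. By definition, $\mu$ is the term $\Delta_{III_2}$ of \cite[3.5]{LS1}. It has bounded conductor, so we may use the same $X$ for $\theta$ and $\theta_H$. We proceed in three steps.

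(1) Let $j_H:T\to H$ and $j:T\to G$ be admissible, and let $t\in T$ be strongly $G$-regular. We claim that
\begin{equation}\label{factor}
\Delta(j_Ht,jt)=\frac{\epsilon_G}{\epsilon_H}\,\la\pi_j,x\ra\,\mu(t)\,\frac{\Delta^G_{II}(t)}{\Delta^H_{II}(t)} .
\end{equation}
This is the definition of $\Delta$, computed with $j_0$ and the $a$-data $a_\alpha$, provided that the term $\Delta_I$ is $1$.

To check the latter, let $e_{\pm\alpha}$ be root vectors with $[e_\alpha,e_{-\alpha}]=H_\alpha$, where $e_\alpha$ is pinned for simple $\alpha$. Put $l_\alpha=\la e_\alpha,e_{-\alpha}\ra$, so that $a_\alpha=l_\alpha\alpha(X)$. The set $\mathscr K$ is the translate of the Borel subalgebra by $\sum l_\alpha^{-1}e_{-\alpha}$, summed over the simple roots. By \cite[Theorem 5.1]{Ko}, the condition $j_0X\in\mathscr K$ gives $\Delta_I=1$ for the pinning $(l_\alpha e_\alpha)$ and the $a$-data $\alpha(X)$.

The numbers $l_\alpha$ are invariant under the Weyl group. Rescaling the pinning by them multiplies the Tits lift of $w$ by $\prod\alpha^\vee(l_\alpha)$, taken over $\alpha>0$ with $w^{-1}\alpha<0$. Rescaling the $a$-data inserts the same factor into the splitting invariant \cite[2.3]{LS1}. So $\Delta_I=1$ for the pinning $(e_\alpha)$ and the $a$-data $a_\alpha$. This proves \eqref{factor}.

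(2) Let $\gamma$ lie in a fixed compact set of strongly regular elements, and let $c$ be large. The elements $t\in T$ corresponding to $\gamma$ are the $j^{-1}\gamma$, for the admissible $j$ with $\gamma\in jT$. Each $t$ determines its $j$. By Corollary \ref{regular} for $H$,
\[
|D_G(\gamma)|^{1/2}(\Trans S\Theta_{\varphi_H})(\gamma)=\frac{\epsilon_H}{\epsilon_T}\sum_t\Delta(j_Ht,\gamma)\,(\theta_H\Delta_{II}^H)(t).
\]
By \eqref{factor}, this equals
\[
\frac{\epsilon_G}{\epsilon_T}\sum_{j:\ \gamma\in jT}\la\pi_j,x\ra\,(\theta\Delta^G_{II})(j^{-1}\gamma).
\]
Corollary \ref{regular} for $G$ now shows that the identity of the theorem holds at $\gamma$.

(3) Let $s\in G$ be semisimple. Choose $\delta$ so that (iii) applies, so that Theorem \ref{char} applies at $s$, and so that \eqref{stexp} applies in $H$ at every $s_i$. This choice does not depend on $\varphi$. By (ii), the difference of the two sides at $s\exp Y$, for $Y\in\fg_s\cap\cU(\delta)$, is a linear combination of functions $\hat\mu^{G_s}_{X'}(Y)$, with $X'$ geometrically conjugate to $jX$.

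Let $\Xi$ be as in Proposition \ref{unique}. For $c$ large, step (2) shows that this combination vanishes on $\Xi$. Hence it is zero, and the identity holds on $\Omega(\cC,\delta)$, where $\cC$ is the class of $s$.

Both sides transform under $Z(G)$ by $\theta$, by \cite[4.4]{LS1} and \eqref{factor}. Since $H$ is elliptic, both vanish at elements that are not compact modulo $Z(G)$. By the observation in \ref{inputs}, finitely many $s$ suffice. There are finitely many $(H,\eta)$, and a change of $x$ only multiplies $\Delta$ by a constant. So one $c$ serves for all of them.
\end{proof}

\section{Exhaustion}

We finally show that almost all discrete parameters are covered. Assume that $G$ has compact center, and let $d$ be its absolute rank. Let $\mathscr P(r)$ be the set of classes of discrete parameters that are trivial on $I^r$. We use the finite Galois form of ${}^LG$.

\begin{thm}\label{density}
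Fix $c$ large. As $r\to\infty$, the set $\mathscr P(r)$ has at least $q^{rd}/C$ elements, and $O(q^{r(d-1)})$ of them fail to be $c$-regular.
\end{thm}

\begin{proof}
(1) Take an elliptic maximal torus $T$. It has at least $q^{rd}/C$ characters with $|X|\le q^r/C$ and $m(X)\ge Cq^c$. By \ref{param}, they give $c$-regular elements of $\mathscr P(r)$. The number of characters giving the same element is at most the order of the Weyl group. This proves the lower bound.

(2) Let $\varphi$ be discrete. A power of the image of Frobenius lies in the finite group $S_\varphi$, so $\varphi(W_F)$ is finite. By Jordan's theorem, it has an abelian subgroup of bounded index contained in $\hat G$. Such a subgroup normalizes a maximal torus \cite[II.5.16]{SS}, so a subgroup of bounded index lies in that torus. Now $F$ has finitely many extensions of bounded degree. After enlarging $E$ once and conjugating $\varphi$, we may therefore assume that $\varphi(W_E)$ lies in a fixed maximal torus $\hat T$. We take $c$ so large that $I^c\subset W_E$.

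(3) We count the restrictions $u$ of such $\varphi$ to the inertia group $I_E$. View $u$ as a homomorphism $\mathcal O_E^\times\to\hat T$. On a fixed neighborhood of $1$ it is given by
\[
\lambda(u(\exp y))=\psi\bigl(\tr_{E/F}(y\lambda(Y))\bigr)\qquad(\lambda\in X^*(\hat T)),
\]
for some $Y\in X_*(\hat T)\otimes E$. We have $|Y|\le Cq^r$ if $\varphi\in\mathscr P(r)$. The class of $Y$ modulo a fixed lattice determines $u$ up to boundedly many choices.

Let $\mathscr Z\supset\hat T$ be the centralizer of $u$ in $\hat G$. For $\sigma\in W_F$, the element $\varphi(\sigma)$ normalizes $\mathscr Z$. Multiplying it by an element of $\mathscr Z$, we make it normalize $\hat T$. So there are automorphisms $w_\sigma$ of $X_*(\hat T)$, from a fixed finite set, such that $\sigma Y-w_\sigma Y$ is bounded for all $\sigma\in\Gal(E/F)$.

Thus $Y$ is at bounded distance from the $F$-space defined by the equations $\sigma Y=w_\sigma Y$. Solutions that are independent over $F$ are independent over $E$, as one sees by applying $\sigma$ to a shortest relation. If $\varphi$ is not $c$-regular, some root of $\hat T$ is trivial on $\varphi(I^c)$, and hence bounded on $Y$. Then $Y$ is at bounded distance from one of finitely many $F$-subspaces of dimension at most $d-1$. This leaves $O(q^{r(d-1)})$ possibilities for $u$.

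(4) It remains to bound the number of classes of discrete $\varphi$ with a given $u$. There are finitely many possibilities for $\mathscr Z$. Let $Z$ be its center, which contains the image of $u$, and let $N$ be its normalizer in ${}^LG$. Then $\varphi$ induces a homomorphism
\[
\bar\varphi:W_F/I_E\times\mathrm{SL}_2(\mathbb C)\to N/Z .
\]
It has no invariants on $\mathrm{Lie}(N/Z)$, because $\varphi$ is discrete and acts semisimply. The group $W_F/I_E$ is an extension of $\mathbb Z$ by a finite group, so $H^1$ and $H^0$ have the same dimension, and $H^1$ vanishes too. Hence $\bar\varphi$ has an open orbit in the variety of homomorphisms with given restriction to $\mathrm{SL}_2(\mathbb C)$. There are finitely many classes of such restrictions. So the $\bar\varphi$ fall into finitely many $\mathscr Z^\circ$-classes, independently of $u$.

Up to $Z$-conjugacy, the number of lifts of $\bar\varphi$ that restrict to $u$ is at most the order of $H^1(W_F/I_E,Z)$. This group depends only on $\bar\varphi$. It is finite, since $Z^{W_F}\subset S_\varphi$ is finite.
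\end{proof}

\begin{thebibliography}{FKS}\small
\bibitem[Ad]{Ad} J. Adler: {\it Refined anisotropic $K$-types and supercuspidal representations}, Pacific J. Math. {\bf 185} (1998).
\bibitem[Bo]{Bo} A. Bouaziz: {\it Sur les caract\`eres des groupes de Lie r\'eductifs non connexes}, J. Funct. Anal. {\bf 70} (1987).
\bibitem[BK]{BK} C. Bushnell and P. Kutzko: {\it Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. {\bf 77} (1998).
\bibitem[DR]{DR1} S. DeBacker and M. Reeder: {\it Depth-zero supercuspidal $L$-packets and their stability}, Ann. of Math. {\bf 169} (2009).
\bibitem[DS]{DS} S. DeBacker and L. Spice: {\it Stability of character sums for positive-depth, supercuspidal representations}, J. Reine Angew. Math. {\bf 742} (2018).
\bibitem[Du]{Du} M. Duflo: {\it Construction de repr\'esentations unitaires d'un groupe de Lie}, C.I.M.E. lectures, 1980.
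\bibitem[FS]{FS} L. Fargues and P. Scholze: {\it Geometrization of the local Langlands correspondence}, {\tt arXiv:2102.13459}.
\bibitem[Fi]{Fi} J. Fintzen: {\it Types for tame $p$-adic groups}, Ann. of Math. {\bf 193} (2021).
\bibitem[FK]{FK} J. Fintzen and T. Kaletha: {\it Supercuspidal representations and types via double covers and the Fourier--Weil representation}, {\tt arXiv:2611.31396}.
\bibitem[FKS]{FKS} J. Fintzen, T. Kaletha and L. Spice: {\it A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. {\bf 172} (2023).
\bibitem[FSc]{FSc} J. Fintzen and D. Schwein: {\it Construction of tame supercuspidal representations in arbitrary residue characteristic}, preprint, 2025.
\bibitem[Fu]{Fu} C. Fu: {\it Stability of elliptic Fargues--Scholze $L$-packets}, preprint, 2025.
\bibitem[HC]{HC} Harish-Chandra: {\it Admissible invariant distributions on reductive $p$-adic groups}, Univ. Lecture Ser. {\bf 16}, Amer. Math. Soc., 1999.
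\bibitem[HII]{HII} K. Hiraga, A. Ichino and T. Ikeda: {\it Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. {\bf 21} (2008), and the correction in the same volume.
\bibitem[Ho1]{Ho1} R. Howe: {\it On the character of Weil's representation}, Trans. Amer. Math. Soc. {\bf 177} (1973).
\bibitem[Ho2]{Ho2} R. Howe: {\it Tamely ramified supercuspidal representations of $\mathrm{GL}_n$}, Pacific J. Math. {\bf 73} (1977).
\bibitem[Ka1]{Ka1} T. Kaletha: {\it Epipelagic $L$-packets and rectifying characters}, Invent. Math. {\bf 202} (2015).
\bibitem[Ka2]{Ka2} T. Kaletha: {\it Rigid inner forms of real and $p$-adic groups}, Ann. of Math. {\bf 184} (2016).
\bibitem[Ka3]{Ka3} T. Kaletha: {\it Regular supercuspidal representations}, J. Amer. Math. Soc. {\bf 32} (2019).
\bibitem[K]{Kim} J.-L. Kim: {\it Supercuspidal representations: an exhaustion theorem}, J. Amer. Math. Soc. {\bf 20} (2007).
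\bibitem[KM]{KM} J.-L. Kim and F. Murnaghan: {\it $K$-types and $\Gamma$-asymptotic expansions}, J. Reine Angew. Math. {\bf 592} (2006).
\bibitem[KY]{KY} J.-L. Kim and J.-K. Yu: {\it Construction of tame types}, Progr. Math. {\bf 323}, Birkh\"auser, 2017.
\bibitem[Ko]{Ko} R. Kottwitz: {\it Transfer factors for Lie algebras}, Represent. Theory {\bf 3} (1999).
\bibitem[KS]{KS} R. Kottwitz and D. Shelstad: {\it Foundations of twisted endoscopy}, Ast\'erisque {\bf 255} (1999).
\bibitem[LS1]{LS1} R. Langlands and D. Shelstad: {\it On the definition of transfer factors}, Math. Ann. {\bf 278} (1987).
\bibitem[LS2]{LS2} R. Langlands and D. Shelstad: {\it Descent for transfer factors}, The Grothendieck Festschrift II, Birkh\"auser, 1990.
\bibitem[LSh]{LSh} E. Lapid and M. Shusterman: {\it Supercuspidal, discrete, and elliptic densities for reductive groups over non-archimedean local fields}, {\tt arXiv:2611.09555}.
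\bibitem[LNY]{LNY} B. Liu, S. Nie and Z. Yu: {\it A geometric construction of supercuspidal representations}, {\tt arXiv:2610.34326}.
\bibitem[Mi]{Mi} M. Mishra: {\it Local Langlands correspondence for tame supercuspidal representations}, {\tt arXiv:2605.05201}.
\bibitem[Mu]{Mu} F. Murnaghan: {\it Characters of supercuspidal representations of classical groups}, Ann. Sci. \'Ecole Norm. Sup. {\bf 29} (1996).
\bibitem[N]{Ngo} B. C. Ng\^o: {\it Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES {\bf 111} (2010).
\bibitem[SS]{SS} T. Springer and R. Steinberg: {\it Conjugacy classes}, Lecture Notes in Math. {\bf 131}, Springer, 1970.
\bibitem[Th]{Th} T. Thomas: {\it The character of the Weil representation}, J. London Math. Soc. {\bf 77} (2008).
\bibitem[W1]{W1} J.-L. Waldspurger: {\it Le lemme fondamental implique le transfert}, Compositio Math. {\bf 105} (1997).
\bibitem[W2]{W2} J.-L. Waldspurger: {\it Endoscopie et changement de caract\'eristique}, J. Inst. Math. Jussieu {\bf 5} (2006).
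\bibitem[Yu]{Yu} J.-K. Yu: {\it Construction of tame supercuspidal representations}, J. Amer. Math. Soc. {\bf 14} (2001).
\end{thebibliography}
\end{document}
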